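# Seven ample divisors and finiteness of integral points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the complement of seven ample divisors on a projective variety over a number field has only finitely many integral points, provided that no four of the divisors meet. This is the case $m=3$ of Levin's finiteness conjecture, and it settles that conjecture for divisors in general position on a threefold. The number seven is optimal. The main step is a degeneracy theorem on surfaces for divisors which may have common components.

## 1. Introduction

By Siegel's theorem, an affine curve with at least three points at infinity has only finitely many integral points. In higher dimension, one may ask how many ample divisors have to be removed from a projective variety for the same conclusion to hold.

Let $K$ be a number field, $S$ a finite set of places containing the Archimedean ones, and $\mathcal O_S$ the ring of $S$-integers. Let $X$ be a projective variety over $K$ and $D$ an effective Cartier divisor on $X$. We call a set $R\subset (X\setminus D)(K)$ *integral* if, for every regular function $f$ on $X\setminus D$, there is $c\in K^\times$ such that $cf(R)\subset\mathcal O_S$. The $\mathcal O_S$-points of any model of $X\setminus D$ form such a set.

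Suppose that $D=D_1+\dots+D_r$, where the $D_j$ are ample and effective and at most $m$ of them pass through any point. Levin conjectured that every integral set is finite as soon as $r>2m$ [12, Conjecture 5.4A]. For divisors in general position on a variety of dimension $n$, one has $m=n$, and the conjecture says that $2n+1$ divisors suffice.

The case $m=1$ is Siegel's theorem. The case $m=2$ was proved by Levin [12], following Corvaja and Zannier [5]. For arbitrary $m$, the conjecture is known for hyperplanes [16] and for numerically proportional divisors [14]. Without any hypothesis on the classes, Levin obtained finiteness for $r>2m\dim X$. We refer to the introduction of [9] for a survey.

On threefolds, degeneracy of integral points was studied by Corvaja, Levin and Zannier [4] and by Autissier [1, 2]. Autissier showed that $2n$ ample divisors in general position on a Cohen–Macaulay variety of dimension $n\geqslant2$ prevent integral sets from being Zariski dense. To deduce finiteness, one has to treat every surface $Y$ in the threefold. Such a surface may contain components of the curves $D_i\cap D_j$, so that the restricted divisors no longer intersect properly. Levin's bound $r>4m$ for surfaces then gives finiteness from thirteen divisors on. We obtain the conjectured number.

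**Theorem 1.1.** *Let $X$ be a projective variety over $K$. Let $D_1,\dots,D_7$ be ample effective Cartier divisors on $X$, no four of which have a common point. Then every integral set of points of $X\setminus(D_1+\dots+D_7)$ is finite.*

No assumption is made on the singularities or on the classes of the divisors. Six divisors do not suffice. Indeed, for six planes in general position in $\mathbb P^3$, the line joining $D_1\cap D_2\cap D_3$ to $D_4\cap D_5\cap D_6$ meets their union in only two points.

Theorem 1.1 rests on the following statement, in which common components are allowed.

**Theorem 1.2.** *Let $Y$ be a smooth, geometrically connected, projective surface over $K$, and let $m\geqslant3$. Let $D_1,\dots,D_r$ be big effective divisors on $Y$, at most $m$ of which pass through any point. Assume either that $m=3$ and $r\geqslant7$, or that $r\geqslant 10m/3$. Then no integral set of points of $Y\setminus(D_1+\dots+D_r)$ is Zariski dense.*

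We do not prove Levin's conjecture for $m\geqslant4$.

The Diophantine input is the Subspace Theorem, applied to filtered spaces of sections as in the work of Faltings–Wüstholz [6] and Corvaja–Zannier [5]. The resulting constants are integrals of volumes, as in [2, 13, 15]. The idea of balancing the multiplicities of the divisors is due to Levin [12], and Autissier [1] carried it out with a fixed point theorem.

The new part is the estimate on surfaces. We replace the divisors by pencils and bound the relevant integral of volumes in terms of the Newton polytopes of the algebraic relations between triples of pencils. An inequality for concave functions of three variables bounds the contribution of each polytope by a count of valuations at which all three pencils have a pole. The hypothesis on the incidences of the divisors controls the sum of these counts.

Section 2 proves the inequality for concave functions. Section 3 recalls filtered linear series and states the criterion for degeneracy. Sections 4 and 5 verify the criterion on surfaces and on threefolds. The two theorems are deduced in Section 6.

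## 2. Concave functions on an octant

For a vector $u$ with non-negative coordinates, $|u|$ denotes the sum of the coordinates. In this section, $(i,j,k)$ always denotes a permutation of $(1,2,3)$, and $e_1,e_2,e_3$ is the standard basis of $\mathbb R^3$.

### 2.1. Supporting planes along the faces

Let $\Lambda\subset\mathbb R^3_{\geqslant0}$ be a finite set such that each coordinate vanishes at some point of $\Lambda$. For $u\in\mathbb R^3_{\geqslant0}$, put
$$\Delta(u)=\min_{p\in\Lambda}\langle p,u\rangle,\qquad \Delta_{ij}(u)=\Delta(u_ie_i+u_je_j),\qquad \eta=\Delta-\Delta_{12}-\Delta_{13}-\Delta_{23}.$$
The function $\Delta$ vanishes on the coordinate axes. Hence $\eta(u)=0$ whenever a coordinate of $u$ vanishes.

**Definition 2.1.** For $s>0$, choose a point $p^{ij}(s)\in\Lambda$ which minimises $p_i+sp_j$ and which, among the minimisers, has the smallest $k$-th coordinate. Denote this coordinate by $\tau_{ij}(s)$. Note that $\tau_{ij}(1)=\tau_{ji}(1)$. We put
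$$\Theta_{ij}=\frac12\tau_{ij}(1)+\frac14\int_0^1\big(\tau_{ij}(s)+\tau_{ji}(s)\big)\,ds,$$
$$\delta_i(s)=\tau_{ij}(s)+\tau_{ik}(s)-p^{ij}_j(s)-p^{ik}_k(s).$$

By minimality, one has
$$p^{ij}_i+sp^{ij}_j\leqslant p^{ik}_i+sp^{ik}_j\qquad\text{and}\qquad p^{ik}_i+sp^{ik}_k\leqslant p^{ij}_i+sp^{ij}_k.$$
Adding these inequalities shows that $\delta_i(s)\geqslant0$.

The function $f(s)=\Delta(e_i+se_j)$ is concave, piecewise linear and eventually constant, and $f(0)=0$. For all but finitely many $s$,
$$p^{ij}_j(s)=f'(s),\qquad p^{ij}_i(s)=f(s)-sf'(s).\tag{2.1}$$
Such a function is a non-negative linear combination of the functions $\min(1,s/\kappa)$ with $\kappa>0$. Therefore $\Delta_{ij}$ is a non-negative linear combination of the functions $\min(u_i,u_j/\kappa)$.

### 2.2. A linear majorant

**Lemma 2.2.** *For every $u\in\mathbb R^3_{\geqslant0}$, one has*
$$\eta(u)\leqslant\frac14\sum_{i=1}^3u_i\int_0^1\delta_i(s)\,ds.$$

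*Proof.* We may assume that all $u_i$ are positive and that $|u|=1$. Put
$$L_{ij}(s)=u_i\,p^{ij}_i(s)+(1-u_i)\,p^{ij}_j(s).$$
Divide the inequality $\Delta(u)\leqslant\langle p^{ij}(s),u\rangle$ by $u_k$, divide $\Delta(u)\leqslant\langle p^{ik}(s),u\rangle$ by $u_j$, and add. This gives
$$\frac{1-u_i}{u_ju_k}\,\Delta(u)\leqslant\delta_i(s)+\frac{L_{ij}(s)}{u_k}+\frac{L_{ik}(s)}{u_j}.\tag{2.2}$$
We shall find intervals $W_i\subset[0,1]$, possibly empty, such that
$$\sum_i\frac{u_i(1-u_i)}{4u_ju_k}\operatorname{length}(W_i)=1\tag{2.3}$$
and such that, for every pair $\{i,j\}$,
$$\frac{u_i}4\int_{W_i}L_{ij}+\frac{u_j}4\int_{W_j}L_{ji}\leqslant u_k\,\Delta_{ij}(u).\tag{2.4}$$
The lemma then follows by integrating (2.2) against $\frac{u_i}4\,ds$ over $W_i$, summing over $i$, and using $\delta_i\geqslant0$.

The intervals will depend only on $u$. By (2.1), both sides of (2.4) are linear in the function $\Delta_{ij}$. So it suffices to check (2.4) when $\Delta_{ij}$ is the function $\min(u_i,u_j/\kappa)$. In that case $L_{ij}(s)$ equals $(1-u_i)/\kappa$ for $s<\kappa$ and equals $u_i$ for $s>\kappa$.

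Suppose that $W_i=[a,b]$ with $u_ib\leqslant1-u_i$, and put $B=\int_a^bL_{ij}$. We claim that
$$\kappa B\leqslant(1-u_i)(b-a),\qquad B\leqslant u_ib+1-u_i-2\sqrt{a\,u_i(1-u_i)}.\tag{2.5}$$
For $\kappa\in[a,b]$, one has $B=u_i(b-\kappa)+(1-u_i)(1-a/\kappa)$. The first inequality follows from $u_i\kappa\leqslant1-u_i$, and the second from the inequality of arithmetic and geometric means. For $\kappa<a$, the number $B$ has the same value as for $\kappa=a$. For $\kappa>b$, the number $\kappa B$ has the same value as for $\kappa=b$. Hence (2.5) holds for all $\kappa>0$.

**Case 1: some $u_i$ exceeds $1/2$.** Take $W_j=W_k=\emptyset$ and $W_i=[a,b]$, where
$$a=\frac{(u_j-u_k)^2}{u_i(1-u_i)},\qquad b=\frac{1-u_i}{u_i}.$$
Then $b-a=4u_ju_k/(u_i(1-u_i))$, which gives (2.3). By (2.5),
$$\frac{u_i}4B\leqslant\frac{u_ju_k}\kappa,\qquad B\leqslant2(u_j+u_k)-2|u_j-u_k|\leqslant4u_k.$$
This proves (2.4) for the two pairs containing $i$. For the third pair, the left side of (2.4) is zero.

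**Case 2: all $u_i$ are at most $1/2$.** For each $i$, take $W_i=[a_i,1]$, where
$$1-a_i=\frac{4u_ju_k}{1-u_i}\leqslant1-u_i.$$
The left side of (2.3) is then $|u|=1$. After exchanging $i$ and $j$ and rescaling $\Delta_{ij}$ if necessary, we may assume that $\kappa\leqslant1$. Then $L_{ji}=1-u_j$ on $\mathopen]0,1\mathclose[$, and (2.4) reads
$$\frac{u_i}4B+u_iu_ju_k\leqslant u_k\min(u_i,u_j/\kappa).$$
The first inequality of (2.5) bounds the left side by $(1+\kappa)u_iu_ju_k/\kappa$, which is at most $u_ju_k/\kappa$.

It remains to show that $B\leqslant4u_k(1-u_j)$. Put $x=1-2u_j$ and $y=1-2u_k$, so that $x,y\geqslant0$ and $x+y=2u_i\leqslant1$. One has
$$4a_iu_i(1-u_i)=(x+y)(x+y-2xy),\qquad 1-4u_k(1-u_j)=y-x+xy.$$
Since
$$(x+y)(x+y-2xy)-(y-x+xy)^2=xy\,(4-4y-xy)\geqslant0,$$
the second inequality of (2.5) gives the required bound. ∎

**Proposition 2.3.** *There exists $d\in\mathbb R^3_{\geqslant0}$ such that*
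$$\Delta(u)+\tfrac23\eta(u)\leqslant\langle d,u\rangle\quad\text{for all }u\in\mathbb R^3_{\geqslant0},\qquad |d|\leqslant\tfrac23(\Theta_{12}+\Theta_{13}+\Theta_{23}).$$

*Proof.* Let $\mathbf 1=(1,1,1)$, and let $q\in\Lambda$ satisfy $|q|=\Delta(\mathbf 1)$. Put $d_i=q_i+\frac16\int_0^1\delta_i$. The first inequality follows from Lemma 2.2.

For each pair $\{i,j\}$, one has $|q|\leqslant|p^{ij}(1)|=\Delta_{ij}(\mathbf 1)+\tau_{ij}(1)$. By (2.1), $\int_0^1p^{ij}_j=\Delta_{ij}(\mathbf 1)$. Therefore
$$|d|\leqslant\frac13\sum_{i<j}\big(\Delta_{ij}(\mathbf 1)+\tau_{ij}(1)\big)+\frac16\sum_{i<j}\Big(\int_0^1(\tau_{ij}+\tau_{ji})-2\Delta_{ij}(\mathbf 1)\Big)=\frac23\sum_{i<j}\Theta_{ij}.\qquad∎$$

## 3. Filtered linear series

In this section, $Y$ is a normal, geometrically integral, projective variety of dimension $\ell\geqslant1$ over $K$.

### 3.1. Order functions

An *order function* on a finite-dimensional $K$-vector space $V$ is a map $\omega:V\to[0,+\infty]$ such that $e^{-\omega}$ is an ultrametric norm for the trivial absolute value on $K$. Its *degree* is
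$$\deg\omega=\int_0^{+\infty}\dim\{g\in V:\omega(g)\geqslant\tau\}\,d\tau.$$
This is also the maximum of $\sum_i\omega(g_i)$ over all bases $(g_i)$ of $V$. The maximum is attained by every basis adapted to the filtration $\{\omega\geqslant\tau\}$. Any two filtrations admit a common adapted basis [5, Lemma 3.2]. Hence, for three order functions,
$$\omega\geqslant\omega'+\omega''\quad\Longrightarrow\quad\deg\omega\geqslant\deg\omega'+\deg\omega''.\tag{3.1}$$

### 3.2. Mean order along a valuation

By a *valuation* we mean a real valuation $w$ of $K(Y)$ which is trivial on $K$. It has a centre on every projective birational model of $Y$. Using local equations at the centre, one defines $w(G)$ for every $\mathbb R$-Cartier divisor $G$ on a normal model. This number is linear in $G$, and it is non-negative when $G$ is effective.

We put $H^0(G)=\{g\in K(Y)^\times:(g)+G\geqslant0\}\cup\{0\}$. In all limits below, $n$ tends to infinity through the factorials. Then
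$$\ell!\,n^{-\ell}\dim H^0(nG)\longrightarrow\operatorname{vol}(G).$$
For $\mathbb Q$-divisors this is [11, Example 11.4.7]. The general case follows by approximating $G$ from above and from below, since the volume is continuous.

**Definition 3.1.** Let $A$ be a big effective $\mathbb R$-Cartier divisor on $Y$ and let $w$ be a valuation. Denote by $\omega_{w,n}$ the order function $g\mapsto w(g)+n\,w(A)$ on $H^0(nA)$. The *mean order* of $A$ along $w$ is
$$\mu_A(w)=\liminf_n\frac{\deg\omega_{w,n}}{n\dim H^0(nA)}.$$

Let $(G_\tau)_{0\leqslant\tau\leqslant b}$ be a continuous family of effective $\mathbb R$-divisors on a smooth model dominating $Y$, with $w(G_\tau)\geqslant\tau$. We omit pull-backs from the notation. The subspace $H^0(n(A-G_\tau))$ of $H^0(nA)$ is contained in $\{\omega_{w,n}\geqslant n\tau\}$. By Fatou's lemma,
$$\mu_A(w)\geqslant\frac1{\operatorname{vol}(A)}\int_0^b\operatorname{vol}(A-G_\tau)\,d\tau.\tag{3.2}$$

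### 3.3. A criterion for degeneracy

We use the Subspace Theorem in the following form [3, Corollary 7.2.5]. Here $H$ is the multiplicative projective height, and the absolute values are normalised accordingly.

*For each $v\in S$, let $L_{v,1},\dots,L_{v,N}$ be linearly independent linear forms on $K^N$, and let $\varepsilon>0$. The non-zero $x\in\mathcal O_S^N$ satisfying $\prod_{v\in S}\prod_i|L_{v,i}(x)|_v<H(x)^{-\varepsilon}$ lie in finitely many hyperplanes.*

The next proposition is the argument of Corvaja and Zannier, expressed in terms of valuations.

**Proposition 3.2.** *Let $A$ be a big effective $\mathbb R$-Cartier divisor on $Y$. Assume that there exists $c>1$ such that $\mu_A(w)\geqslant c\,w(A)$ for every valuation $w$. Then no integral set of points of $Y\setminus\operatorname{Supp}A$ is Zariski dense.*

*Proof.* Suppose that $R$ is a dense integral set. Since $Y$ has only countably many closed subsets, $R$ contains a sequence $(y_\nu)$ which has only finitely many terms in each proper closed subset.

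As $A$ is big and effective, some $H^0(n_0A)$ contains a transcendence basis $g_1,\dots,g_\ell$ of $K(Y)$. Put
$$h_\nu=\sum_{i=1}^\ell\sum_{v\in S}\log^+|g_i(y_\nu)|_v.$$
By integrality, $h_\nu$ differs from the sum of the logarithmic heights of the $g_i(y_\nu)$ by a bounded amount. Hence $h_\nu\to+\infty$, by Northcott's theorem.

Every $g\in K(Y)^\times$ is algebraic over $K(g_1,\dots,g_\ell)$, so the logarithmic height of $g(y_\nu)$ is $O(h_\nu)$. Fix a non-principal ultrafilter. For $v\in S$, the limit along this ultrafilter
$$w_v(g)=\lim_\nu\frac{-\log|g(y_\nu)|_v}{h_\nu}$$
is finite and defines a valuation. One has $\sum_{i,v}\max(0,-w_v(g_i))=1$ and $-w_v(g_i)\leqslant n_0w_v(A)$. Thus $\sum_vw_v(A)>0$.

Fix a large $n$ and put $N=\dim H^0(nA)$. Choose a basis of $H^0(nA)$ taking values in $\mathcal O_S$ on $R$, and let $x_\nu\in\mathcal O_S^N$ be its value at $y_\nu$. Each hyperplane contains $x_\nu$ for only finitely many $\nu$, and $\log H(x_\nu)=O(h_\nu)$.

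For each $v\in S$, let $(g_{v,i})_i$ be a basis adapted to $\omega_{w_v,n}$. Apply the Subspace Theorem to the corresponding linear forms, take logarithms, divide by $h_\nu$, and pass to the limit. Letting $\varepsilon\to0$, we obtain $\sum_{v,i}w_v(g_{v,i})\leqslant0$. Equivalently,
$$\sum_{v\in S}\deg\omega_{w_v,n}\leqslant nN\sum_{v\in S}w_v(A).$$
Hence $c\sum_vw_v(A)\leqslant\sum_v\mu_A(w_v)\leqslant\sum_vw_v(A)$, which is a contradiction. ∎

## 4. Pencils on a surface

Let $Y$ be a smooth, geometrically connected, projective surface over $K$. Let $f_1,\dots,f_r:Y\to\mathbb P^1$ be morphisms which are pairwise algebraically independent as rational functions. Put $P_j=f_j^*(\infty)$ and $z_j=1/f_j$.

Each $P_j$ is nef and has intersection number zero with all of its components. For $i\ne j$, one has
$$P_i\cdot P_j=[K(Y):K(z_i,z_j)]>0.$$
We assume throughout this section that at most $m$ of the $P_j$ pass through any point, where $m\geqslant3$. Minima of divisors are taken coefficient by coefficient.

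### 4.1. Newton polytopes

Let $T=\{i,j,k\}$ be a set of three indices. The push-forward of the cycle $[Y]$ under $(f_i,f_j,f_k)$ is a divisor on $(\mathbb P^1)^3$. Let $F_T$ be its equation in the affine coordinates $z_i,z_j,z_k$, and let $E_T\subset\mathbb N^T$ be the set of exponents occurring in $F_T$.

The polynomial $F_T$ is a power of an irreducible polynomial and is not divisible by any variable. Hence each coordinate vanishes at some point of $E_T$. For $t\in\mathbb R^T_{\geqslant0}$, we write $\operatorname{ord}_tF_T=\min_{e\in E_T}\langle e,t\rangle$.

**Lemma 4.1.** *Fix $i\ne j$ and positive real numbers $c_i,c_j$. For $k\notin\{i,j\}$, let $n_k$ be the smallest value of $e_k$ among those $e\in E_{\{i,j,k\}}$ which minimise $c_ie_i+c_je_j$. Then*
$$\sum_kn_k\leqslant(m-2)\,P_i\cdot P_j.$$

*Proof.* Let $v$ be the monomial valuation of $K(z_i,z_j)$ with weights $c_i,c_j$, extended to an algebraic closure $\Omega$. There are $P_i\cdot P_j$ embeddings $\sigma:K(Y)\to\Omega$ over $K(z_i,z_j)$.

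As a polynomial in the $k$-th variable, $F_{\{i,j,k\}}$ is proportional to the characteristic polynomial of $z_k$, whose roots are the $\sigma(z_k)$. By the theory of Newton polygons, $n_k$ is the number of $\sigma$ such that $v(\sigma(z_k))>0$.

For each $\sigma$, the centre of $v\circ\sigma$ lies on $P_i$ and on $P_j$. It therefore lies on at most $m-2$ other divisors $P_k$. Summing over $\sigma$ gives the inequality. ∎

Let $I$ be a set of indices, let $t_j$ ($j\in I$) be positive rational numbers, and put $M_j=P_j/t_j$. We say that a smooth projective model $Y'\to Y$ *orders* the $M_j$ if, in a neighbourhood of each point of $Y'$, their pull-backs are totally ordered. Such a model exists: it suffices to make all the ideals $\mathcal O(-NM_i)+\mathcal O(-NM_j)$ invertible, for a sufficiently divisible $N$.

**Lemma 4.2.** *Let $Y'$ order the $M_j$, and let $T=\{i,j,k\}$ with $i,j\in I$. On $Y'$, one has*
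$$t_it_j\,\min(M_i,M_j)\cdot P_k=\operatorname{ord}_{(t_i,t_j,0)}F_T.$$
*If moreover $k\in I$, then*
$$-t_it_jt_k\,\min(M_i,M_j,M_k)^2=\operatorname{ord}_{(t_i,t_j,t_k)}F_T.$$

*Proof.* We may work over $\overline K$. By homogeneity, we may assume that the $t_j$ are integers. Let $N$ be a common multiple of them.

We begin with the second formula. Put $Z=\min(M_i,M_j,M_k)$. The ideal $\mathfrak a=(z_i^{N/t_i},z_j^{N/t_j},z_k^{N/t_k})$ is supported at the origin and pulls back to $\mathcal O_{Y'}(-NZ)$. By [7, §§4.2–4.3], its Samuel multiplicity on the cycle defined by $F_T$ is $-N^2Z^2$.

Substitute $z_l=y_l^{t_l}$ for $l\in T$. This substitution is finite and flat of degree $t_it_jt_k$, so it multiplies the Samuel multiplicity by $t_it_jt_k$. It turns $\mathfrak a$ into a reduction of the $N$-th power of the maximal ideal. It turns $F_T$ into a polynomial of multiplicity $\operatorname{ord}_tF_T$ at the origin. The new Samuel multiplicity is therefore $N^2\operatorname{ord}_tF_T$, as required.

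For the first formula, let $\Gamma$ be the fibre $\{z_k=\gamma\}$ for a general $\gamma$. Its push-forward under $(f_i,f_j)$ has equation $F_T(z_i,z_j,\gamma)$, whose set of exponents is the projection of $E_T$. The Samuel multiplicity of $(z_i^{N/t_i},z_j^{N/t_j})$ on this cycle is $N\min(M_i,M_j)\cdot\Gamma$. The same substitution concludes the proof. ∎

### 4.2. Choice of the multiplicities

For $a\in\mathbb R^r_{\geqslant0}$, put $A=\sum_ja_jP_j$. When $A^2>0$, let
$$\pi_j=\frac{a_jP_j\cdot A}{A^2},$$
so that $|\pi|=1$. For each triple $T=\{i,j,k\}$, let $\Delta_T$ and $\eta_T$ be the functions attached in §2.1 to the set
$$\Lambda_T=\{(a_ja_ke_i,\ a_ia_ke_j,\ a_ia_je_k):e\in E_T\}.$$
We regard them as functions on $\mathbb R^r_{\geqslant0}$ through the projection to $\mathbb R^T_{\geqslant 0}$. They depend continuously on $a$. If $u_l=a_lt_l$ for $l\in T$, then
$$\Delta_T(u)=a_ia_ja_k\operatorname{ord}_tF_T.\tag{4.1}$$
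We put
$$\Phi_a(u)=\frac2{A^2}\sum_T\Big(\Delta_T(u)+\frac23\eta_T(u)\Big),\qquad\theta=\frac{2m-1}{3r}.$$
Neither $\pi$ nor $\Phi_a$ changes when $a$ is multiplied by a positive number.

**Proposition 4.3.** *Assume that $\theta<1/2$. There exist $a,d\in\mathbb R^r_{\geqslant0}$ such that*

1. *$A^2=1$;*
2. *$\Phi_a(u)\leqslant\langle d,u\rangle$ for all $u\in\mathbb R^r_{\geqslant0}$;*
3. *$\pi_j+d_j\leqslant\theta$ for every $j$ such that $a_j>0$.*

*Proof.* For a small $\varepsilon>0$, consider the compact convex sets
$$\mathcal A=\{a\in\mathbb R^r_{\geqslant0}:|a|=1,\ \max_ja_j\leqslant1-\varepsilon\},\qquad\mathcal B=\{d\in\mathbb R^r_{\geqslant0}:|d|\leqslant\tfrac23(m-2)\}.$$
One has $A^2>0$ on $\mathcal A$. For $a\in\mathcal A$, let $\mathcal D(a)$ be the set of $d\in\mathcal B$ satisfying (2). This set is convex, and the correspondence $\mathcal D$ has a closed graph.

We first show that $\mathcal D(a)$ is non-empty. Suppose that all $a_j$ are positive. Let $\tau^T_{ij}$ and $\Theta^T_{ij}$ be the quantities of Definition 2.1 for $\Lambda_T$. Lemma 4.1, applied with $(c_i,c_j)=(a_j,sa_i)$, gives
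$$\sum_{T\supset\{i,j\}}\tau^T_{ij}(s)\leqslant(m-2)\,a_ia_j\,P_i\cdot P_j\qquad(s>0).$$
The same bound therefore holds for $\sum_T\Theta^T_{ij}$. Let $d^T$ be the vector given by Proposition 2.3, extended by zero. Since $\sum_{i<j}a_ia_jP_i\cdot P_j=A^2/2$, the vector $(2/A^2)\sum_Td^T$ belongs to $\mathcal D(a)$. By compactness of $\mathcal B$ and closedness of the graph, $\mathcal D(a)$ is non-empty for every $a\in\mathcal A$.

To $(a,d)\in\mathcal A\times\mathcal B$, associate the product of the set of minimisers of $b\mapsto\langle\pi(a)+d,b\rangle$ on $\mathcal A$ with the set $\mathcal D(a)$. This correspondence has non-empty convex values and a closed graph. By Kakutani's theorem [10], it has a fixed point $(a,d)$. Note that
$$|\pi+d|\leqslant1+\tfrac23(m-2)=r\theta.$$

Suppose that $a_j=1-\varepsilon$ for some $j$. Within $\mathcal A$, one can then transfer a little weight from $j$ to any other index. Thus $\pi_j+d_j$ is the smallest coordinate of $\pi+d$, and so $\pi_j\leqslant\theta$. On the other hand, $P_j\cdot A\geqslant\varepsilon$ and $A^2=2a_jP_j\cdot A+O(\varepsilon^2)$, whence $\pi_j=\frac12+O(\varepsilon)$. This is impossible if $\varepsilon$ is small enough.

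Hence all $a_j$ are smaller than $1-\varepsilon$. The same transfer argument shows that $\pi_j+d_j$ is the smallest coordinate of $\pi+d$ whenever $a_j>0$. This proves (3). Rescaling $a$ gives (1). ∎

### 4.3. An integral of self-intersection numbers

Let $a$ be such that $A^2=1$, and let $I$ be a non-empty set of indices on which $a$ is positive. Let $t_j$, $M_j$ and $Y'$ be as in Lemma 4.2. Put $u_j=a_jt_j$ for $j\in I$ and $u_j=0$ otherwise, and let $U=|u|$.

For $\tau\in[0,U]$, define an effective $\mathbb R$-divisor on $Y'$ by
$$G_\tau=\min\Big\{\sum_{j\in I}b_jM_j\ :\ 0\leqslant b_j\leqslant u_j,\ \sum_{j\in I}b_j=\tau\Big\}.\tag{4.2}$$
Near any point of $Y'$, the minimum is attained by a single choice of $(b_j)$: one fills the $b_j$ in increasing order of the $M_j$.

**Proposition 4.4.** *For every real number $\lambda$, one has*
$$\int_0^U(A-\lambda G_\tau)^2\,d\tau=U-\lambda\langle\pi,u\rangle-2\lambda\sum_T\big(\Delta_T(u)+(\lambda-1)\eta_T(u)\big).$$

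*Proof.* Let $\Gamma$ be a prime divisor on $Y'$. Let $\varphi_\Gamma$ be the non-decreasing step function on $[0,U]$ which, for each $j\in I$, takes the value $\operatorname{ord}_\Gamma M_j$ on an interval of length $u_j$. Then $\operatorname{ord}_\Gamma G_\tau=\int_0^\tau\varphi_\Gamma$. Consequently
$$2\int_0^UG_\tau\,d\tau=\sum_{(i,j)\in I^2}u_iu_j\min(M_i,M_j).$$
We intersect this with $A$. The diagonal terms give $\langle\pi,u\rangle$. For $i\ne j$, the divisor $\min(M_i,M_j)$ has intersection number zero with $P_i$ and with $P_j$. By Lemma 4.2 and (4.1), we obtain
$$2\int_0^UA\cdot G_\tau\,d\tau=\langle\pi,u\rangle+2\sum_T\big(\Delta_T(u)-\eta_T(u)\big).\tag{4.3}$$

Now let $\Gamma$ and $\Gamma'$ be prime divisors which meet, the case $\Gamma=\Gamma'$ being allowed. Since $Y'$ orders the $M_j$, the functions $\varphi_\Gamma$ and $\varphi_{\Gamma'}$ can be built from the same labelled partition of $[0,U]$. One has
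$$\int_0^U\operatorname{ord}_\Gamma G_\tau\,\operatorname{ord}_{\Gamma'}G_\tau\,d\tau=\iiint_{\sigma,\sigma'<\tau}\varphi_\Gamma(\sigma)\varphi_{\Gamma'}(\sigma')\,d\sigma\,d\sigma'\,d\tau.$$
The domain of integration consists of two of the six chambers of $[0,U]^3$ determined by the order of the coordinates. We symmetrise, multiply by $\Gamma\cdot\Gamma'$, and sum over $\Gamma$ and $\Gamma'$. This gives
$$\int_0^UG_\tau^2\,d\tau=\frac13\sum_{(i,j,k)\in I^3}u_iu_ju_k\,\min(M_i,M_j,M_k)\cdot\operatorname{med}(M_i,M_j,M_k),$$
where $\operatorname{med}$ is the coefficientwise median.

If an index $i$ is repeated, the median is $M_i$ and the minimum is supported on $P_i$. The corresponding term vanishes.

For distinct indices, write $Z$ for the minimum, and put $Z_{ij}=\min(M_i,M_j)$. The median is $Z_{ij}+Z_{ik}+Z_{jk}-2Z$. The divisors $Z_{ij}-Z$ and $M_k-Z$ have disjoint supports, and $Z\cdot M_k=0$. Hence $Z\cdot Z_{ij}=Z_{ij}\cdot M_k+Z^2$, and
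$$Z\cdot\operatorname{med}(M_i,M_j,M_k)=Z_{ij}\cdot M_k+Z_{ik}\cdot M_j+Z_{jk}\cdot M_i+Z^2.$$
By Lemma 4.2 and (4.1), the product of this number with $u_iu_ju_k$ is $-\eta_T(u)$. Since $\eta_T(u)=0$ when $T\not\subset I$, we get
$$\int_0^UG_\tau^2\,d\tau=-2\sum_T\eta_T(u).\tag{4.4}$$
The proposition follows from (4.3) and (4.4). ∎

### 4.4. Lower bound for the mean order

**Theorem 4.5.** *Assume either that $m=3$ and $r\geqslant7$, or that $r\geqslant10m/3$. Then there exist a nef and big divisor $A=\sum_ja_jP_j$, with $a_j\geqslant0$, and a number $c>1$, such that $\mu_A(w)\geqslant c\,w(A)$ for every valuation $w$.*

*Proof.* One has $\theta\leqslant5/21$ in the first case and $\theta<1/5$ in the second. Choose $a$ and $d$ as in Proposition 4.3, and put $\lambda=5/3$.

Let $w$ be a valuation with $w(A)>0$, and let $I=\{j:a_jw(P_j)>0\}$. The centre of $w$ lies on $P_j$ for every $j\in I$, so $I$ has at most $m$ elements. Therefore
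$$p:=\sum_{j\in I}\pi_j\leqslant\min(1,m\theta).$$
For $j\in I$, choose a rational number $t_j$ with $0<t_j\leqslant w(P_j)$, and use the notation of §4.3.

One has $w(M_j)\geqslant1$ for $j\in I$. Near the centre of $w$, the minimum in (4.2) is attained by a single choice of $(b_j)$. Hence $w(G_\tau)\geqslant\tau$. By (3.2),
$$\mu_A(w)\geqslant\lambda\int_0^U\operatorname{vol}(A-\lambda G_\tau)\,d\tau.$$

Taking $b_j=\tau u_j/U$ in (4.2) shows that $A\cdot G_\tau\leqslant p\tau/U$. If $A\cdot(A-\lambda G_\tau)>0$, the Riemann–Roch theorem gives $\operatorname{vol}(A-\lambda G_\tau)\geqslant(A-\lambda G_\tau)^2$. Otherwise $\lambda A\cdot G_\tau\geqslant1$, and the Hodge index theorem gives $(A-\lambda G_\tau)^2\leqslant(\lambda A\cdot G_\tau-1)^2$. Writing $x_+=\max(x,0)$, we have in both cases
$$\operatorname{vol}(A-\lambda G_\tau)\geqslant(A-\lambda G_\tau)^2-\Big(\frac{\lambda p\tau}U-1\Big)_+^2.$$
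Since $\lambda-1=2/3$, Propositions 4.4 and 4.3 yield
$$\mu_A(w)\geqslant\lambda U-\lambda^2\big(\langle\pi,u\rangle+\Phi_a(u)\big)-\frac{(\lambda p-1)_+^3}{3p}\,U\geqslant\Big(\lambda-\lambda^2\theta-\frac{(\lambda p-1)_+^3}{3p}\Big)U.$$

The last fraction is a non-decreasing function of $p$. In the first case, $p\leqslant5/7$, so the coefficient of $U$ is at least
$$\frac53-\frac{125}{189}-\frac{64}{19845}=1+\frac{41}{19845}.$$
In the second case, $p\leqslant1$, so it is at least
$$\frac53-\frac59-\frac8{81}=1+\frac1{81}.$$
Finally, $U$ tends to $w(A)$ as each $t_j$ tends to $w(P_j)$. ∎

## 5. Ample divisors on a threefold

For Cohen–Macaulay varieties, the estimate of this section is essentially due to Autissier [2]. We follow his concavity argument. Characteristic polynomials take the place of regular sequences, so that normality is enough.

**Proposition 5.1.** *Let $Y$ be a normal, geometrically integral, projective threefold over $K$. Let $D_1,\dots,D_7$ be ample effective Cartier divisors on $Y$, no four of which have a common point. Then there exist positive integers $a_j$ such that $A=\sum_ja_jD_j$ satisfies $\mu_A(w)\geqslant\frac{13}{12}w(A)$ for every valuation $w$.*

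*Proof.* Maximise $\prod_ja_j$ on the compact set of $a\in\mathbb R^7_{\geqslant0}$ such that $A^3=1$. At a maximum, the Lagrange condition gives $a_jD_j\cdot A^2=A^3/7$ for all $j$. By perturbing and rescaling, we obtain positive integers $a_j$ such that $a_jD_j\cdot A^2\leqslant\frac2{13}A^3$.

Let $w$ be a valuation with $w(A)>0$, let $\xi$ be its centre, and let $I=\{j:\xi\in D_j\}$. For $j\in I$, let $z_j$ be a local equation of $D_j$ at $\xi$. The intersection $\bigcap_{j\in I}D_j$ has dimension at most $3-\#I$. Otherwise, by ampleness, it would have a common point with $4-\#I$ further divisors. Thus the $z_j$ form part of a system of parameters of $\mathcal O_{Y,\xi}$.

The completion $\widehat{\mathcal O}$ of $\mathcal O_{Y,\xi}$ is a normal domain. By Cohen's structure theorem, it is finite over a power series ring $B$ over a field, whose variables include the $z_j$. The valuation $w$ extends by continuity to a semivaluation of $\widehat{\mathcal O}$ with values in $[0,+\infty]$.

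For $t\in\mathbb R^I_{\geqslant0}$, let $v_t$ be the monomial valuation of $B$ which gives weight $t_j$ to $z_j$ and weight zero to the other variables. Let $s\in\widehat{\mathcal O}$, and let $b_1,b_2,\ldots\in B$ be the non-leading coefficients of its characteristic polynomial, in decreasing order of degree. Put
$$\omega_t(s)=\min_i\frac{v_t(b_i)}i.$$
This is the minimum of $v(s)$ over the extensions $v$ of $v_t$ to the fraction field of $\widehat{\mathcal O}$. Hence $\omega_t$ is ultrametric. It has the following three properties.

- The function $t\mapsto\omega_t(s)$ is an infimum of linear forms, so $\omega_{t+t'}\geqslant\omega_t+\omega_{t'}$.
- If $z_j^q$ divides $s$, then $\omega_t(s)\geqslant qt_j$.
- If $t_j=w(D_j)$ for all $j\in I$, then $w\geqslant v_t$ on $B$. The characteristic equation of $s$ then gives $w(s)\geqslant\omega_t(s)$.

Embed $H^0(nA)$ in $\widehat{\mathcal O}$ by $g\mapsto g\prod_{j\in I}z_j^{na_j}$. The three properties and (3.1) give
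$$\deg\omega_{w,n}\geqslant\sum_{j\in I}w(D_j)\sum_{q\geqslant1}\dim H^0(nA-qD_j).$$
By [11, Theorem 2.2.15], one has $\operatorname{vol}(A-\tau D_j)\geqslant A^3-3\tau\,D_j\cdot A^2$. Fatou's lemma now yields
$$\mu_A(w)\geqslant\sum_{j\in I}w(D_j)\,\frac{A^3}{6\,D_j\cdot A^2}\geqslant\frac{13}{12}\sum_{j\in I}a_jw(D_j)=\frac{13}{12}\,w(A).\qquad∎$$

## 6. Finiteness of integral points

*Proof of Theorem 1.2.* Since $D_j$ is big, the space $H^0(nD_j)$ generates a field of transcendence degree two when $n$ is large. Its elements which are algebraic over a given field $K(f)$ thus form a proper subspace. We can therefore choose, one after the other, functions $f_j\in H^0(nD_j)$ which are pairwise algebraically independent.

After blowing up points above $D_1+\dots+D_r$, we may assume that the $f_j$ are morphisms to $\mathbb P^1$. The divisor $P_j=f_j^*(\infty)$ is supported on the inverse image of $D_j$. Hence at most $m$ of the $P_j$ pass through any point.

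Let $A$ be the divisor given by Theorem 4.5. An integral set of points of $Y\setminus(D_1+\dots+D_r)$ is also an integral set in the complement of $\operatorname{Supp}A$. By Proposition 3.2, it is not Zariski dense. ∎

*Proof of Theorem 1.1.* Put $D=D_1+\dots+D_7$, and suppose that $R$ is an infinite integral set. Let $Y$ be an irreducible component of positive dimension of the Zariski closure of $R$. The set $R\cap Y$ is dense in $Y$. Hence $Y$ is geometrically integral and is not contained in $D$.

The restrictions of the $D_j$ to $Y$ are ample and effective, and no four of them have a common point. In particular $\dim Y\leqslant3$.

Let $Y'\to Y$ be the normalisation or a resolution of singularities. A dense subset of $R\cap Y$ lifts to $Y'(K)$. Since $X\setminus D$ is affine, every regular function on the inverse image of $Y\setminus D$ is integral over the image of $\mathcal O(X\setminus D)$. The lifted set is therefore integral and Zariski dense.

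If $\dim Y=3$, this contradicts Propositions 5.1 and 3.2, applied to the normalisation. If $\dim Y=2$, it contradicts Theorem 1.2, applied to a resolution with $m=3$ and $r=7$.

If $\dim Y=1$, then $Y$ meets each of the seven divisors, and each of its points lies on at most three of them. Thus the affine curve $Y\setminus D$ has at least three geometric points at infinity. By Siegel's theorem [3, §7.3; 8, Part D], the set $R\cap Y$ is finite, which is again a contradiction. ∎
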